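# Structure and number of Latin squares with no transversal

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random Latin square has a transversal with high probability, while a construction going back to Euler and Maillet gives many squares of even order that have none. We show that this construction is the typical reason for failure. If $n=2^kq$ with $q$ odd and $k\ge1$ fixed, a random Latin square of order $n$ has no transversal with probability $2^{-kn^2+O(n\log^2n)}$, and almost every such square follows Maillet's pattern outside boundedly many rows, columns and symbols. For $n\equiv2\pmod 4$, almost every transversal-free square has a subsquare of order $n/2$, and we obtain an asymptotic formula for their number. For odd $n$, where Ryser's conjecture says that the probability is zero, we show that it is at most $n^{-cn^2}$. The exponent remains undetermined when $2^k$ exceeds a small power of $n$.

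## 1. Introduction

Write $n=2^kq$ with $q$ odd, and choose one of the $L_n$ Latin squares of order $n$ uniformly at random. A *transversal* is a set of $n$ cells using every row, column and symbol. Let $T_n$ be the number of squares with no transversal, and let $p_n=T_n/L_n$. Kwan [Kw] proved that $p_n\to0$. Ryser's conjecture asserts that $T_n=0$ for odd $n$; see the survey [M3].

For even $n$ there is a classical obstruction, due to Euler and Maillet [Mai]. Take the addition table of $\mathbb Z_{2^k}$ and replace each entry by a Latin square of order $q$, using a separate set of $q$ symbols for each group element. The resulting *step-type* square has no transversal. Cavenagh and Wanless [CW] studied the problem of estimating $T_n$. They used step-type squares to show that $T_n\ge(q/e^2)^{n^2}$, constructed many further examples, and left the true number open.

We show that their lower bound is essentially exact unless $2^k$ is very large. Theorem 16 states that, for $2\le2^k\le n^{1/4000}$,
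$$p_n=2^{-kn^2}\exp\big(O(2^{48k}\,n\log^2n)\big),$$
and that $p_n\le n^{-n^2/5000}$ for all other large $n$, odd $n$ included. Theorem 17 says that, in the first range, a typical transversal-free square is of step type apart from a few exceptional rows, columns and symbols. When $n\equiv2\pmod4$ no exceptions are needed, and Theorem 18 gives
$$T_n\sim\frac14\binom n{n/2}^3L_{n/2}^4,$$
with relative error at most $2^{-(1-o(1))n^2}$.

Earlier work on transversals in random Latin squares concerns typical squares. Gould and Kelly [GK] found Hamilton transversals. Eberhard, Manners and Mrazović [EMM] counted transversals asymptotically, under a spectral condition that holds with high probability. Bowtell and Montgomery [BM] found decompositions into transversals. We know of no earlier bound of the form $p_n\le e^{-\Omega(n^2)}$. To reach the correct exponent we have to treat squares that are far from quasirandom. For arbitrary large squares, Montgomery [M2] found a partial transversal with $n-1$ cells.

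Our proof uses the absorbing method of Rödl, Ruciński and Szemerédi [RRS]. Classes of interchangeable vertices, and the lattices built on them, come from Lo and Markström [LM], Keevash and Mycroft [KM], and Han [H]. We use the absorbing template of [M1]. Extracting algebraic structure from small switches, and absorbing sets of sum zero, are central ideas in [M2] and, for the latter, in the work of Müyesser and Pokrovskiy [MP]. The main additions here are a hypothesis weak enough to fail with extremely small probability, polynomial bounds for the lattice, and an application of Kneser's theorem that identifies the obstruction.

## 2. Structural results for rich Latin squares

This section is deterministic. We define a weak noncommutativity condition, called richness, and show that a rich square with no transversal is close to a blow-up of a small abelian group. There are four steps.

- *Switches:* the rows, columns and symbols fall into a few classes whose members are interchangeable (Section 2.2).
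- *Small sets:* the classes generate a small abelian group, and bounded sets of sum zero can be absorbed (Section 2.3).
- *Large matchings:* any suitable small matching with the correct sum extends to a transversal (Section 2.4).
- *Obstructions:* such a matching exists unless $n$ is even and $2^k$ divides the order of the group (Section 2.5).

### 2.1. Basic definitions

We regard a Latin square $L$ as a 3-uniform hypergraph on $V=R\cup C\cup S$. The three *parts* are the rows, columns and symbols, and the edges are the *cells* $(r,c,s)$. Two vertices in different parts lie in exactly one cell, and a transversal is a perfect matching.

A vertex set is *balanced* if it meets the three parts equally, and a *triple* is a balanced set of size 3. A set is *matchable* if it is the vertex set of a possibly empty matching.

A *labelling* is a map $\varphi$ from $V$ to a finite abelian group $G$. The label of a set is $\varphi(U)=\sum_{v\in U}\varphi(v)$. The labels of the cells of any transversal sum to $\varphi(V)$; this is the observation behind the Delta lemma (see [CW]).

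For $X\subseteq V$, we call $\varphi$ a *$(G,X)$-pattern* if every cell disjoint from $X$ has label $0$, and every element of $G$ labels some vertex outside $X$ in each part. We then write $R_a$, $C_a$, $S_a$ for the sets of rows, columns and symbols outside $X$ with label $a$.

**Lemma 1.** *In a $(G,X)$-pattern, each of the sets $R_a,C_a,S_a$ has size within $3|X|$ of $n/|G|$.*

*Proof.* Given $b,c\in G$, take a row in $R_{-b-c}$. Apart from those meeting $X$, its cells match $C_b$ with $S_c$. So $|C_b|$ and $|S_c|$ differ by at most $|X|$. Hence the numbers $|C_b|$ differ from one another by at most $2|X|$, and their mean is within $|X|$ of $n/|G|$. The other parts are symmetric. ∎

A *pivot* for the rows is a pair $p=(c,s)\in C\times S$. For each row $a$, define $c_a$ and $s_a$ by requiring that $(a,c_a,s)$ and $(a,c,s_a)$ be cells. Let $a\circ b$ be the row of the cell containing $c_a$ and $s_b$. The table of $\circ$ is a Latin square, and the row $o$ of the cell containing $c$ and $s$ is an identity. Put
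$$\Pi_p=\{(a\circ b,\;b\circ a):a,b\in R,\ a\circ b\ne b\circ a\}.$$
Pivots for columns and for symbols are defined symmetrically. We call $L$ *$K$-rich* if $|\Pi_p|\ge n^2/K$ for every pivot $p$ of each of the three kinds.

Throughout the paper, $K$ is an integer with
$$K_0\le K\le n^{1/1000},\tag{1}$$
where $K_0$ is a sufficiently large absolute constant. In particular $n$ is large. Implied constants are absolute. **For the rest of Section 2, $L$ is $K$-rich.**

### 2.2. Switches

Let $x\neq y$ lie in the same part. An *$(x,y)$-switch* is a set $J$, containing neither vertex, such that $J\cup\{x\}$ and $J\cup\{y\}$ are both matchable. Switches can be concatenated. If $J$ is an $(x,y)$-switch and $J'$ is a $(y,z)$-switch, where $x\ne z$ and $J$, $J'$, $\{x,y,z\}$ are pairwise disjoint, then $J\cup\{y\}\cup J'$ is an $(x,z)$-switch.

Our basic switch is a failure of the classical Thomsen closure condition.

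**Lemma 2.** *Let $p$ be a pivot. For each $(x,y)\in\Pi_p$ we can choose an $(x,y)$-switch $J_p(x,y)$ of size 8 so that the following holds. If $v$ is not a vertex of $p$ and one of $x,y$ is fixed, then $v\in J_p(x,y)$ for at most two values of the other.*

*Proof.* Say $p=(c,s)$. Choose $a,b$ with $x=a\circ b$ and $y=b\circ a$, and let
$$J_p(x,y)=\{a,b,c,c_a,c_b,s,s_a,s_b\}.$$
Since $x\ne y$, the rows $a,b,o$ are distinct. So these eight vertices are distinct, and $x,y\notin\{a,b\}$ by cancellation. The two matchings are
$$(x,c_a,s_b),\ (a,c,s_a),\ (b,c_b,s)\qquad\text{and}\qquad(y,c_b,s_a),\ (a,c_a,s),\ (b,c,s_b).$$
Any one of $a,b,c_a,c_b,s_a,s_b$, together with $x$ or with $y$, determines $(a,b)$. A given vertex can play at most two of these six roles. ∎

**Lemma 3.** *Let $Y$ consist of $K^3$ vertices of one part, and let $|Z|\le n/K^3$. Then some two vertices of $Y$ have a switch of size 20 that avoids $Z$.*

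*Proof.* We may assume that $Y\subseteq C$. Choose, independently and uniformly, a symbol $s$, a row $x$, columns $y_1,y_2\in Y$, and pivots $p_1,p_2$ for the rows. Let $r_i$ be the row for which $(r_i,y_i,s)$ is a cell, and let $E_i$ be the event that $(x,r_i)\in\Pi_{p_i}$.

Given $y_i$ and $p_i$, the pair $(x,r_i)$ is uniform, so $\mathbb P(E_i)\ge1/K$. Given $s$ and $x$, the two events are independent and equally likely. By Cauchy–Schwarz,
$$\mathbb P(E_1\cap E_2)\ge K^{-2}.$$

Let $J_i=J_{p_i}(x,r_i)$ if $E_i$ holds, and $J_i=\emptyset$ otherwise. Put $Z'=Z\cup Y$, so $|Z'|\le2n/K^3$. Each of the following events has probability $O(K^{-3})$.

1. *Either $y_1=y_2$, or one of $s,x,r_1,r_2$ lies in $Z'$.* This is immediate.
2. *$J_i$ meets $Z'\cup\{s,r_{3-i}\}$.* Condition on $s,y_1,y_2$, which fixes this set and $r_i$. The pivot $p_i$ meets the set with probability $O(K^{-3})$. If it does not, Lemma 2 leaves at most $2(|Z'|+2)$ bad values of $x$.
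3. *$J_1$ meets $J_2$.* Condition on $s,x,y_1,p_1$, which fixes $J_1$. The pivot $p_2$ meets $J_1$ with probability $O(1/n)$. If it does not, Lemma 2 leaves at most 16 bad values of $r_2$, and hence of $y_2$.

As $K$ is large, some outcome satisfies $E_1\cap E_2$ and avoids all these events. Then $J_1\cup\{x\}\cup J_2$ is an $(r_1,r_2)$-switch. Using the cells $(r_i,y_i,s)$, we see that $J_1\cup J_2\cup\{x,r_1,r_2,s\}$ is a $(y_1,y_2)$-switch. ∎

**Lemma 4.** *Each part can be partitioned into at most $K^8$ classes, each of size at least $n/K^{17}$, with the following property. Whenever $|Z|\le n/K^{11}$, any two vertices in the same class have a switch of size at most $K^4$ avoiding $Z$.*

*Proof.* Define a graph on each part by joining two vertices if, for every set of at most $n/K^9$ vertices, they have a switch of size 20 avoiding that set. This graph has no independent set of size $K^3$. Otherwise we could take a witnessing set for each of its pairs, and their union would contradict Lemma 3.

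By Turán's theorem, any set of at least $n/4$ vertices in a part induces average degree at least $n/(4K^3)-1$. Mader's theorem [Mad] says that a graph of average degree at least $4t$ has a $t$-connected subgraph. Apply it repeatedly with $t=\lceil n/K^4\rceil$. This covers at least $3n/4$ vertices of each part by at most $K^4$ disjoint *pieces*, each inducing a $t$-connected graph.

Let $x,y$ lie in one piece and let $|Z|\le n/K^{10}$. A shortest $x$–$y$ path with interior avoiding $Z$ exists. It is induced, so it has fewer than $2K^3$ vertices. Choose disjoint switches for its edges, avoiding $Z$ and the path, and concatenate them. This gives an $(x,y)$-switch of size at most $42K^3$ avoiding $Z$.

We now construct the classes of rows; the other parts are symmetric. For pieces $B\subseteq C$ and $D\subseteq S$, let $R(B,D)$ be the set of rows having at least $n/(2K^8)$ cells with column in $B$ and symbol in $D$. Every row has at least $n/2$ cells whose column and symbol both lie in pieces, so these sets cover $R$. There are $|B||D|\ge n^2/K^8$ cells meeting both $B$ and $D$, so $|R(B,D)|\ge n/(2K^8)$.

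Let $x,y\in R(B,D)$ and $|Z|\le n/K^{11}$. Choose disjoint cells $(x,b,d)$ and $(y,b',d')$ with $b,b'\in B\setminus Z$ and $d,d'\in D\setminus Z$. Next choose a $(b,b')$-switch and a $(d,d')$-switch, avoiding $Z$, these cells and each other. Together with $b,b',d,d'$ they form an $(x,y)$-switch of size at most $84K^3+4\le K^4$.

Finally, there are at most $K^8$ sets $R(B,D)$, so we can greedily give each one $\lceil n/K^{17}\rceil$ of its own rows. Assign every remaining row to any set containing it. ∎

### 2.3. Small sets

Fix the classes of Lemma 4. Consider integer combinations of classes, and let $\mathbb A$ be the group of those whose coefficients have the same sum on each of the three parts. Write $|v|$ for the $\ell_1$-norm.

Let $A,B,D$ be classes of rows, columns and symbols respectively. We call $A+B+D$ a *dense type* if $A\cup B\cup D$ contains at least $n^2/K^{42}$ cells. By averaging, any two classes from different parts extend to a dense type.

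Let $\Lambda\le\mathbb A$ be generated by the dense types. The *cost* $\|v\|$ is the least number of terms in an expression for $v$ as a signed sum of dense types; it is infinite if $v\notin\Lambda$. Cost satisfies the triangle inequality. Fix a dense type $\tau_0=A_0+B_0+D_0$, and put
$$Q=\{A-A_0:A\text{ a class of rows}\},\qquad\text{so that }|Q|\le K^8.$$

**Lemma 5.** *For each $v\in\mathbb A$ there is $w\in Q$ with $\|v-w\|\le6|v|$.*

*Proof.* Write $v$ as a signed sum of $|v|$ classes, and cancel each negative term by adding a dense type. At cost at most $|v|$, we reach a sum of $j$ classes from each part, where $j\le2|v|/3$. If $j=0$ we are done.

Suppose that $P_1,P_2$ are classes in different parts, and that $P_1'$ is any class in the same part as $P_1$. Choose $P_3$ with $P_1+P_2+P_3$ dense, and then $P_2'$ with $P_1'+P_2'+P_3$ dense. This exchanges $P_1+P_2$ for $P_1'+P_2'$ at cost at most 2.

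Use $j$ exchanges to turn all row terms into $A_0$, always partnering them with a column term. Use $2j$ more to turn all column and symbol terms into $B_0$ and $D_0$, always partnering them with the first row term. We reach $j\tau_0+w$ for some $w\in Q$. After subtracting $j\tau_0$, the total cost is at most $|v|+7j\le6|v|$. ∎

Thus $\Gamma=\mathbb A/\Lambda$ has order at most $K^8$. We also need short elements of $\Lambda$ to be cheap.

**Lemma 6.** *If $v\in\Lambda$ and $|v|\le9$, then $\|v\|\le K^{17}$.*

*Proof.* Let $\ell=\lfloor8\log_2K\rfloor+1$, and put $\rho_i=400\ell\cdot4^i$ for $0\le i<\ell$. We claim that, for some $i$, no element of $Q-Q$ has cost in $(\rho_i,2\rho_i]$.

Otherwise choose such an element $d_i$ for each $i$, and consider the $2^\ell$ subset sums of the $d_i$. If $i$ is the largest index at which two subsets differ, the difference of their sums has cost greater than
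$$\rho_i-2\sum_{j<i}\rho_j\ge\rho_0>24\ell.$$
Each subset sum has $\ell_1$-norm at most $2\ell$, so by Lemma 5 it is within cost $12\ell$ of an element of $Q$. These elements must be distinct, which contradicts $2^\ell>|Q|$.

Let $\rho=\rho_i$ be given by the claim. Declare $w\sim w'$ if $\|w-w'\|\le\rho$. This is an equivalence relation on $Q$.

For a class $P$, let $P_0$ be the member of $\{A_0,B_0,D_0\}$ in the same part. The vector $\tau_0$ and the nonzero vectors $P-P_0$ form a basis $\mathcal B$ of $\mathbb A$. For $w\in Q$ and $b\in\pm\mathcal B$, use Lemma 5 to choose $w*b\in Q$ within cost 30 of $w+b$. Then:

- if $w\sim w'$, then $\|w*b-w'*b\|\le\rho+60\le2\rho$, so $w*b\sim w'*b$;
- $(w*b)*b'$ and $(w*b')*b$ are within cost 120, so they are equivalent;
- $(w*b)*(-b)$ and $w$ are within cost 60, so they are equivalent.

Hence $*$ defines an action of the free abelian group $\mathbb A$ on $Q/{\sim}$.

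Any $v\in\mathbb A$ with $|v|\le9$ is a sum of at most 12 elements of $\pm\mathcal B$. It therefore sends $[0]$ to $[w]$ for some $w$ with $\|v-w\|\le360$. If $v$ is a dense type, then $\|w\|\le361\le\rho$, so $v$ fixes $[0]$. The stabilizer of $[0]$ is a subgroup, and so contains $\Lambda$. For $v$ as in the statement, it follows that $\|w\|\le\rho$, and $\|v\|\le\rho+360\le K^{17}$. ∎

Define a labelling $\lambda:V\to\Gamma$ by giving each vertex of a class $P$ the label $P-P_0+\Lambda$. By Lemma 5 and its analogues for columns and symbols, every element of $\Gamma$ labels at least $n/K^{17}$ vertices in each part.

An *absorber* for a set $U$ is a set $F$, disjoint from $U$, such that $F$ and $F\cup U$ are both matchable.

**Corollary 7.** *Let $U$ be balanced, with $|U|\le9$ and $\lambda(U)=0$, and let $|Z|\le n^{0.95}$. Then $U$ has an absorber of size at most $K^{22}$ avoiding $Z$.*

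*Proof.* Let $v=\sum_P|U\cap P|\,P$. Since $U$ is balanced and $\tau_0\in\Lambda$, we have $v+\Lambda=\lambda(U)=0$. By Lemma 6, $v$ is a signed sum of at most $K^{17}$ dense types.

Choose disjoint cells of these types, avoiding $U\cup Z$. Let $M^+$ and $M^-$ be the matchings given by the positive and negative terms. The sets $V(M^+)$ and $U\cup V(M^-)$ meet each class equally. Pair their vertices within classes, and use Lemma 4 to choose a switch for each pair, avoiding $U$, $Z$ and everything chosen earlier. All these choices are possible because, by (1), we always have fewer than $n/K^{42}$ vertices to avoid.

Let $F$ be the union of the cells and switches. To match $F$, use $M^-$, and match each switch together with its end in $V(M^+)$. To match $F\cup U$, use $M^+$, and match each switch together with its other end. ∎

### 2.4. Large matchings

We use two known results. The first is due to Molloy and Reed [MR]. A hypergraph is *linear* if any two edges share at most one vertex.

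**Lemma 8.** *The edges of a linear 3-uniform hypergraph of maximum degree $\Delta\ge2$ can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings.*

The second is Montgomery's template [M1, Lemma 10.7].

**Lemma 9.** *For every large $m$ there is a bipartite graph of maximum degree at most 100, with sides $[3m]$ and $Y\sqcup W$, where $|Y|=|W|=2m$, with the following property. For every $W'\subseteq W$ of size $m$, there is a perfect matching between $[3m]$ and $Y\cup W'$.*

Put $u=\lceil n^{3/4}\rceil$. In the next lemma, the number of uncovered vertices does not grow with the number deleted.

**Lemma 10.** *If $t\le n/20$ vertices are deleted from each part of a Latin square, the remaining hypergraph has a matching that covers all but exactly $u$ vertices of each part.*

*Proof.* Work in the remaining hypergraph. Its parts have size $n'=n-t$, and its degrees satisfy $n'-t\le d(v)\le n'$.

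For a real function $f$ on the vertices, put $f(e)=\sum_{z\in e}f(z)$ and $(Tf)(v)=\sum_{e\ni v}f(e)$. Let $f^\circ$ be obtained from $f$ by subtracting its mean on each part. If $f=f^\circ$, then
$$(Tf)(v)=d(v)f(v)-\sum_zf(z),$$
where $z$ runs over the at most $2t$ vertices in the other two parts that share no edge with $v$. Therefore $\|Tf-n'f\|_\infty\le3t\|f\|_\infty$, and so
$$\|(Tf)^\circ\|_\infty\ge(n-7t)\|f\|_\infty.$$

The map $f\mapsto(Tf)^\circ$ is thus invertible on the space $\{f:f=f^\circ\}$. Solve $(Tf)^\circ=-d^\circ/2$. The solution satisfies $\|f\|_\infty\le t/(2(n-7t))\le1/26$.

Give each edge the weight $\frac12+f(e)\in[\frac14,\frac34]$. The weighted degree $d/2+Tf$ is constant on each part. As the parts have equal size, it has the same value $\Delta\ge n/5$ on all three.

Keep each edge independently with probability equal to its weight. By Chernoff's bound, some outcome has all degrees within $n^{0.6}$ of $\Delta$. Apply Lemma 8 to that outcome. The largest matching in the partition has $n'-O(n^{2/3}\log^4n)\ge n'-u$ edges, and we discard any surplus. ∎

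The matching of Lemma 10 may contain cells with nonzero label, so we need a way to correct its sum. For $X\subseteq V$, let $\Gamma_X$ be the subgroup generated by the $\lambda$-labels of the cells disjoint from $X$.

**Lemma 11.** *There are a set $X$ with $|X|\le24K^8$ and vertex-disjoint matchings $M_1,\dots,M_4$ avoiding $X$, each with fewer than $K^8$ cells, such that for each $i$ every element of $\Gamma_X$ is the total label of a submatching of $M_i$.*

*Proof.* Among all sets satisfying $|X|\le24(|\Gamma|-|\Gamma_X|)$, which include the empty set, choose one with $|\Gamma_X|$ least.

Construct $M_1,\dots,M_4$ in turn, each avoiding $X$ and its predecessors. Let $\Sigma_i\subseteq\Gamma_X$ be the set of total labels of submatchings of $M_i$. Starting from the empty matching, add cells for as long as some available cell enlarges $\Sigma_i$. Fewer than $|\Gamma_X|$ cells are added.

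When the construction of $M_i$ stops, let $X'=X\cup V(M_1\cup\dots\cup M_i)$. The label of every cell avoiding $X'$ stabilizes $\Sigma_i$. As $0\in\Sigma_i$, we have $\Gamma_{X'}\subseteq\Sigma_i$. If $\Sigma_i\ne\Gamma_X$, then $|\Gamma_{X'}|\le|\Gamma_X|/2$ and
$$|X'|\le|X|+12|\Gamma_X|\le24(|\Gamma|-|\Gamma_{X'}|).$$
This contradicts the choice of $X$. ∎

Fix $X$ and $M_1,\dots,M_4$. Let $G=\Gamma/\Gamma_X$, and let $\varphi:V\to G$ be induced by $\lambda$. Then $|G|\le K^8$, and $\varphi$ is a $(G,X)$-pattern.

**Proposition 12.** *Let $M$ be a matching with at most $|X|+1$ cells that covers $X$ and is vertex-disjoint from at least one of $M_1,\dots,M_4$. If $\varphi(V\setminus V(M))=0$, then $M$ extends to a transversal.*

*Proof.* Say $M$ is disjoint from $M_1$, and let $m=\lceil n^{0.9}\rceil$.

*The template.* Form $W$ by choosing $m+2u$ random vertices of each part, outside $V(M\cup M_1)$. With high probability,
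$$\text{every vertex lies in more than }6u\text{ cells whose other two vertices are in }W.\tag{2}$$
Indeed, consider a row and condition on $W\cap C$. The number of such cells is then hypergeometric with mean at least $n^{0.8}/2$, and Chernoff's bound applies. The other parts are symmetric.

Fix such a $W$, and let $Y$ consist of $2m$ further vertices from each part. In each part, place a copy of the graph of Lemma 9 on $[3m]$ and the vertices of $Y\cup W$, omitting $m-2u$ vertices of the set called $W$ in that lemma.

For $i\le3m$, let $\mathcal T_i$ be the family of triples whose three vertices are all neighbours of $i$. Then $|\mathcal T_i|\le10^6$. For every $W'\subseteq W$ with $m$ vertices in each part, $Y\cup W'$ has a partition into triples $T_i\in\mathcal T_i$, $i\le3m$.

Add one further index $i$ for each cell $e\in M_1$, with $\mathcal T_i=\{\emptyset,e\}$. Let $h=3m+|M_1|$ be the number of indices.

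*The absorbing set.* For $1\le i<h$ and $\gamma\in\Gamma$, choose disjoint triples of new vertices $I_{i,\gamma}$ and $O_{i,\gamma}$, with $\lambda$-labels $\gamma$ and $-\gamma$. These will carry a running total from one index to the next. Put $I_{0,0}=O_{h,0}=\emptyset$. Consider all sets of the following forms whose terms are defined:
$$\text{(a) }\ I_{i,\gamma}\cup O_{i,\gamma};\qquad\text{(b) }\ I_{i-1,\gamma}\cup T\cup O_{i,\gamma+\lambda(T)},\quad T\in\mathcal T_i.$$
There are $O(mK^8)$ of them. Each is balanced, has at most nine vertices, and has label $0$. By Corollary 7 we can give each an absorber on new vertices. These choices are possible because only $O(mK^{30})=O(n^{0.93})$ vertices are used in all. Let $F$ be the union of the absorbers and all the sets $I_{i,\gamma}$ and $O_{i,\gamma}$. We claim that
$$F\cup T_1\cup\dots\cup T_h\ \text{ is matchable whenever the }T_i\in\mathcal T_i\text{ are disjoint and }\textstyle\sum_i\lambda(T_i)=0.\tag{3}$$

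To see this, let $\gamma_i=\lambda(T_1)+\dots+\lambda(T_i)$. Take the sets $I_{i-1,\gamma_{i-1}}\cup T_i\cup O_{i,\gamma_i}$ of form (b), and the sets of form (a) with $\gamma\ne\gamma_i$. They partition the vertices in (3) that are not in absorbers. Match each of them together with its absorber, and match the remaining absorbers by themselves.

*Completion.* The set $V(M\cup M_1)\cup Y\cup W\cup F$ is balanced. Delete it and apply Lemma 10. By (2), the $3u$ leftover vertices can be covered greedily by disjoint cells, each using two vertices of $W$. Let $M'$ be the matching formed in these two steps. It leaves uncovered a set $W'\subseteq W$ with exactly $m$ vertices in each part, and
$$V\setminus V(M)=V(M')\sqcup V(M_1)\sqcup F\sqcup Y\sqcup W'.$$

The left side has $\lambda$-label in $\Gamma_X$ by hypothesis. So do $V(M')$, $V(M_1)$ and the absorbers, since they are matchable and avoid $X$. The rest of $F$ has label $0$. Hence $\lambda(Y\cup W')\in\Gamma_X$.

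Choose $M_1'\subseteq M_1$ with total label $-\lambda(Y\cup W')$. By (3), the set $F\cup Y\cup W'\cup V(M_1')$ is matchable. A matching of it, together with $M$, $M'$ and $M_1\setminus M_1'$, is a transversal. ∎

### 2.5. Obstructions

It remains to decide whether $X$ can be covered by cells with the correct sum. We use Kneser's theorem [Kn] in the following form. If $D_1,\dots,D_j$ are nonempty subsets of a finite abelian group whose sumset has trivial stabilizer, then
$$|D_1+\dots+D_j|\ge1+\sum_i(|D_i|-1).$$

**Theorem 13.** *Let $n=2^kq$ with $q$ odd, let $K$ satisfy (1), and let $L$ be a $K$-rich Latin square of order $n$ with no transversal. Then $k\ge1$, and $L$ has a $(G,X)$-pattern in which $|G|\le K^8$, $|X|\le24K^8$, and $2^k$ divides $|G|$. Moreover:*

1. *if $|G|=2^k$, then $G$ is cyclic, and the pattern can be chosen to use each label exactly $q$ times in each part;*
2. *if $|G|=2$, then we can in addition take $X=\emptyset$.*

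*Proof.* Take $G,X,\varphi$ from Section 2.4. For $x\in X$, let $D_x\subseteq G$ be the set of labels carried by at least $\sqrt n$ cells through $x$. All but $K^8\sqrt n$ of the cells through $x$ have labels in $D_x$. Put $\Sigma=\sum_{x\in X}D_x$, with $\Sigma=\{0\}$ if $X$ is empty.

Given any elements $d_x\in D_x$, we can greedily choose disjoint cells $e_x$ with $e_x\cap X=\{x\}$ and $\varphi(e_x)=d_x$, all avoiding $V(M_1)$. So Proposition 12 shows that $\varphi(V)\notin\Sigma$.

Let $\bar G$ be the quotient of $G$ by the stabilizer of $\Sigma$, and let $g=|\bar G|$. Bars denote images in $\bar G$. Then $\bar\varphi$ is a $(\bar G,X)$-pattern, $\bar\Sigma$ has trivial stabilizer, and
$$\bar\varphi(V)\notin\bar\Sigma.\tag{4}$$
Put $F_x=\bar\varphi(x)-\bar D_x$. As $|\bar\Sigma|\le g-1$, Kneser's theorem gives
$$\sum_{x\in X}(|F_x|-1)\le g-2.\tag{5}$$

Let $\mu_x$ be the distribution of $\bar\varphi(x)-\bar\varphi(e)$, where $e$ is uniform among the cells through $x$ with $\varphi(e)\in D_x$. Its support is $F_x$. We think of $\mu_x$ as a fractional label for $x$. With $R_a,C_a,S_a$ defined by $\bar\varphi$, we claim that every $a\in\bar G$ satisfies
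$$|R_a|+\sum_{x\in X\cap R}\mu_x(a)=\frac ng+O(n^{-0.4}).\tag{6}$$
The same then holds for columns and symbols, by symmetry.

Write $\xi=|X|$, $\xi_C=|X\cap C|$, $\xi_S=|X\cap S|$ and $n^*=n-\xi_C-\xi_S$. We count the cells whose column and symbol lie outside $X$ and have labels summing to $-a$. By Lemma 1, the numbers $|C_b|$ and $|S_b|$ differ from their respective means by $O(\xi)$. So the count is
$$\sum_b|C_b||S_{-a-b}|=\frac{(n-\xi_C)(n-\xi_S)}g+O(g\xi^2)=\frac{nn^*}g+O(g\xi^2).$$

Now count by rows. A row outside $X$ contributes only if it lies in $R_a$, and then it contributes all its cells that avoid $X$. At most $\xi^2$ cells have both column and symbol in $X$, so these rows contribute $|R_a|n^*+O(\xi^2)$ in total. A row $x\in X$ contributes $\mu_x(a)n^*+O(K^8\sqrt n)$. Dividing by $n^*$ and using (1) proves (6). Note that the error in (6) is $o(1/g)$.

Suppose that $g\nmid n$. Then $n/g$ is at distance at least $1/g$ from every integer. By (6), for each $a$ there is a row $x\in X$ with $0<\mu_x(a)<1$. So the sets $F_x$ with $x\in X\cap R$ and $|F_x|\ge2$ cover $\bar G$, which gives
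$$\sum_{x\in X\cap R}(|F_x|-1)\ge g/2.$$
The columns contribute at least $g/2$ as well, contradicting (5). Thus $g\mid n$.

By (6), the integers $t_a=n/g-|R_a|$ are nonnegative, and they sum to $|X\cap R|$. For $X'\subseteq X\cap R$, sum (6) over $a\in\bigcup_{x\in X'}F_x$. This shows that the corresponding $t_a$ have sum at least $|X'|-o(1)$, and hence at least $|X'|$. By Hall's theorem we can choose $\psi(x)\in F_x$ for each $x\in X\cap R$, using each value $a$ exactly $t_a$ times.

Do the same for columns and symbols, and put $\psi=\bar\varphi$ outside $X$. Then $\psi$ is a $(\bar G,X)$-pattern using each label exactly $n/g$ times in each part. We have
$$\bar\varphi(V)-\psi(V)=\sum_{x\in X}\big(\bar\varphi(x)-\psi(x)\big)\in\bar\Sigma,$$
so (4) implies that
$$0\ne\psi(V)=\frac{3n}g\sum_{a\in\bar G}a.$$

The elements of a finite abelian group sum to zero unless the group has exactly one involution, in which case they sum to that involution. Hence $n/g$ is odd, and the Sylow 2-subgroup of $\bar G$ is nontrivial and cyclic. Its order is therefore $2^k$, so $k\ge1$ and $2^k$ divides $|G|$. If $|G|=2^k$ then $\bar G=G$, and $\psi$ is the pattern required in the first assertion.

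Finally, let $|G|=2$. Then $\psi(V)=1$, and by (5) each $F_x$ is a singleton. So each $x\in X$ lies in at least $\sqrt n-|X|$ cells of $\psi$-label $0$ that meet $X$ only in $x$.

Suppose that some cell $e$ has $\psi(e)=1$. It is disjoint from one of the four matchings $M_i$. Greedily cover $X\setminus e$ by cells of $\psi$-label $0$, avoiding $e$ and $V(M_i)$. Together with $e$ they form a matching $M$ covering $X$, with
$$\varphi(V\setminus V(M))=\psi(V\setminus V(M))=0.$$
Proposition 12 gives a transversal, a contradiction. So every cell has $\psi$-label $0$. ∎

## 3. Structural results for random Latin squares

We now count the squares that are not rich and the squares that have a pattern, and then combine the two estimates.

### 3.1. Counting

Brégman's theorem [Br] bounds the permanent of a square $0/1$ matrix with positive row sums $d_i$ by $\prod_i(d_i!)^{1/d_i}$. The standard estimates for $L_m$ [vLW, Chapter 17], with Stirling's formula, give
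$$\Big(\frac m{e^2}\Big)^{m^2}\le L_m\le\prod_{j=1}^m(j!)^{m/j}=\Big(\frac m{e^2}\Big)^{m^2}e^{O(m\log^2m)}.\tag{7}$$

**Lemma 14.** *If $K$ satisfies (1), the proportion of Latin squares of order $n$ that are not $K$-rich is at most $K^{-n^2/3}$.*

*Proof.* Such a square has a pivot $p$ with $|\Pi_p|<n^2/K$. There are $3n^2$ possible pivots; say $p$ is a pivot for the rows. The square is determined by the bijections $a\mapsto c_a$ and $a\mapsto s_a$ together with the operation $\circ$.

To specify $\circ$, first choose the set $\Pi_p$ and the values $a\circ a$. For each unordered pair of distinct rows there are then at most $|\Pi_p|+n\le2n^2/K$ choices for $(a\circ b,b\circ a)$. So the number of squares is at most
$$3n^2\,(n!)^2\,2^{n^2}\,n^n\,(2n^2/K)^{\binom n2}\le\big(3n/\sqrt K\big)^{n^2}.$$
By (7), the proportion is at most $(3e^2/\sqrt K)^{n^2}\le K^{-n^2/3}$. ∎

**Lemma 15.** *Let $K$ satisfy (1), and let $g_0\geq1$. The proportion of Latin squares of order $n$ having a $(G,X)$-pattern with $g_0\le|G|\le K^8$ and $|X|\le24K^8$ is at most*
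$$g_0^{-n^2}\exp\big(O(K^{16}n\log^2n)\big).$$

*Proof.* Put $\xi=24K^8$. There are $\exp(O(\xi n\log n))$ ways to choose $G$, $X$, the labelling, and all cells meeting $X$. Let $g=|G|$ and $m=\lceil n/g\rceil+4\xi$. What remains is to fill the empty positions of each of the $g^2$ blocks $R_a\times C_b$ with symbols from $S_{-a-b}$. By Lemma 1, these three sets each have size at most $m-\xi$.

Fill a block one row at a time. In each row, both the empty positions and the set of symbols to be placed in them are already determined. When we reach the $i$th row, each column of the block already contains at least $i-1-\xi$ symbols of $S_{-a-b}$. Each position therefore has at most $j=m-i+1$ candidates. As $(d!)^{1/d}$ is increasing, Brégman's theorem allows at most $(j!)^{m/j}$ ways to fill the row.

By (7), the logarithm of the number of ways to fill all the blocks is at most
$$g^2\Big(m^2\log\frac m{e^2}+O(m\log^2m)\Big)=n^2\log\frac n{ge^2}+O(g\xi n\log^2n).$$
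Divide by $L_n\ge(n/e^2)^{n^2}$. ∎

### 3.2. Main results

Recall that $n=2^kq$ with $q$ odd, and that $p_n=T_n/L_n$ is the probability that a random Latin square of order $n$ has no transversal. Write
$$E=2^{48k}\,n\log^2n,$$
and note that $E=o(n^2)$ when $2^k\le n^{1/4000}$.

**Theorem 16.** *Let $n$ be sufficiently large.*

1. *If $2\le2^k\le n^{1/4000}$, then $p_n=2^{-kn^2+O(E)}$. Equivalently, $T_n=(q/e^2)^{n^2}e^{O(E)}$.*
2. *If $n$ is odd, or if $2^k>n^{1/4000}$, then $p_n\le n^{-n^2/5000}$.*

*Proof.* The lower bound in the first assertion is that of Cavenagh and Wanless [CW, Theorem 1], and we recall the argument. Fix a labelling by $\mathbb Z_{2^k}$ that uses each label $q$ times in each part. There are $L_q^{4^k}\ge(q/e^2)^{n^2}$ squares in which every cell has label $0$. None has a transversal, since $V$ has label $3q\cdot2^{k-1}\ne0$. By (7),
$$p_n\ge2^{-kn^2-O(n\log^2n)}.\tag{8}$$

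For the upper bound take $K=\max\{K_0,8^{k+1}\}$, which satisfies (1). By Lemma 14, a random square fails to be $K$-rich with probability at most $2^{-(k+1)n^2}$. By Theorem 13 and Lemma 15 with $g_0=2^k$, it is $K$-rich and has no transversal with probability at most $2^{-kn^2+O(E)}$.

For the second assertion take $K=\lfloor n^{1/1000}\rfloor$. Squares that are not $K$-rich contribute at most $n^{-(1-o(1))n^2/3000}$. If $n$ is odd, Theorem 13 shows that rich squares contribute nothing. If $2^k>n^{1/4000}$, Theorem 13 and Lemma 15 show that they contribute at most $n^{-n^2/4000}e^{o(n^2)}$. ∎

**Theorem 17.** *Suppose that $2\le2^k\le n^{1/4000}$, and let $L$ be a random Latin square of order $n$, conditioned to have no transversal. With probability at least $1-2^{-n^2+O(E)}$, there is a labelling of $L$ by $\mathbb Z_{2^k}$ such that:*

1. *each label is used on exactly $q$ rows, $q$ columns and $q$ symbols;*
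2. *the cells with nonzero label are covered by $O(2^{24k})$ rows, columns and symbols;*
3. *if $k=1$, every cell has label $0$.*

*Proof.* We may assume that $n$ is large. Take $K=\max\{K_0,8^{k+1}\}$. By Theorem 13, a transversal-free square with no such labelling either is not $K$-rich, or has a pattern of the kind counted in Lemma 15 with $g_0=2^{k+1}$. Before conditioning, these events have total probability at most $2^{-(k+1)n^2+O(E)}$. Divide by (8). ∎

**Theorem 18.** *Let $n\equiv2\pmod4$. All but a proportion $2^{-n^2+O(n\log^2n)}$ of the transversal-free Latin squares of order $n$ have a subsquare of order $n/2$, and*
$$T_n=(1+\varepsilon_n)\,\frac14\binom n{n/2}^3L_{n/2}^4,\qquad\text{where }\ 0\le\varepsilon_n\le2^{-n^2+O(n\log^2n)}.$$

*Proof.* Call a labelling by $\mathbb Z_2$ a *halving* if it splits each part equally and gives every cell label $0$. The vertices of label $0$ in a halving form a subsquare of order $n/2$. A square with a halving has no transversal, because $3n/2$ is odd. By Theorem 17, it suffices to count the squares that have a halving.

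The number of pairs consisting of a square and a halving is $\binom n{n/2}^3L_{n/2}^4$. We show that a square with a halving $\psi$ has exactly four.

Let $\psi'$ be any halving, and put $\theta=\psi+\psi'$. Every cell has $\theta$-label $0$, and $\theta$ sums to $0$ on each part. Suppose that $\theta$ is nonconstant on some part, say the rows. A row of label $0$ matches the columns of label $0$ with the symbols of label $0$. A row of label $1$ matches the same columns with the symbols of label $1$. So exactly $n/2$ symbols have label $1$. As $n/2$ is odd, this contradicts $\theta(S)=0$.

Hence $\theta$ is constant on each part, and the three constants sum to $0$. There are four such choices, and each gives a halving. ∎

## 4. Conclusion

### 4.1. Examples

The probability of having no transversal is $2^{-(1+o(1))n^2}$ for $n\equiv2\pmod4$, is $4^{-(1+o(1))n^2}$ for $n\equiv4\pmod8$, and is $8^{-(1+o(1))n^2}$ for $n\equiv8\pmod{16}$. Since (8) holds for every even $n$, the two parts of Theorem 16 show that $\log(1/p_n)=\Theta(kn^2)$ uniformly over all large even $n$.

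### 4.2. Multiples of four

Cavenagh and Wanless [CW] showed that certain step-type squares can be altered in a few rows without acquiring a transversal. For $k\ge2$, an analogue of Theorem 18 would require an estimate for the number of such alterations.

**Question 1.** For $n\equiv4\pmod8$, what is the asymptotic ratio of $T_n$ to the number of squares with a $(\mathbb Z_4,\emptyset)$-pattern?

When $2^k>n^{1/4000}$ we have found only the order of magnitude of $\log(1/p_n)$. If $n$ is a power of 2, the lower bound of [CW] and Theorem 16 leave the wide range
$$n^{(1/2-o(1))n^{3/2}}\le T_n\le n^{(1-1/5000)n^2}.$$

**Question 2.** Is $T_n=q^{n^2}e^{O(n^2)}$ for all even $n$?

### 4.3. Odd orders

We have not proved Ryser's conjecture. Theorem 13 proves it for every large square that is $\lfloor n^{1/1000}\rfloor$-rich. Any large counterexample must therefore have a pivot for which the pair $(a\circ b,b\circ a)$ takes only $O(n^{2-1/1000})$ values.
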